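# Global stability for the nonlinear Maxwell equations in biaxial crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero solution of the quasilinear Maxwell equations in a biaxial crystal is globally stable when the nonlinearity is cubic, as it is for the Kerr effect. Because of conical refraction, waves in such a crystal decay only like $t^{-1/2}$, and existing methods need nonlinearities of higher order. Our smallness condition is translation invariant. For non-magnetic crystals the result is sharp: if the quadratic susceptibility does not vanish, then arbitrarily small data form singularities.

The slow decay occurs only near the points where two wave fronts meet, and we measure this set in coordinates adapted to the fronts. Using a decomposition of Anderson and Pasqualotto, we also obtain global solutions of arbitrarily large energy, emitted by many distant sources.

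## 1. Introduction

Light in a crystal propagates along two wave fronts, and its speed depends on its direction and polarization. The same phenomenon occurs in anisotropic elasticity and in magnetohydrodynamics. The small data theory of nonlinear waves relies on rotations and Lorentz boosts, and such media have neither. This paper treats the basic example, a biaxial crystal.

### 1.1 Formulation of the problem and historical remarks

#### 1.1.1 Rough description of the results

We consider, on $[0,\infty)\times\mathbb R^3$, the equations

$$\partial_tD=\operatorname{curl}H,\qquad \partial_tB=-\operatorname{curl}E,\qquad \operatorname{div}D=\operatorname{div}B=0. \tag{1.1}$$

The unknown is $u=(D,B)$, and $(E,H)=\nabla\mathcal W(u)$ for a smooth energy density $\mathcal W:\mathbb R^6\to\mathbb R$. The nonlinearity is *cubic* if

$$\mathcal W(D,B)=\tfrac12D\cdot AD+\tfrac12|B|^2+O(|u|^4). \tag{1.2}$$

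The inverse permittivity $A$ is a positive definite symmetric matrix. The crystal is *biaxial* if $A$ has three distinct eigenvalues, which we assume throughout. A general constant permeability reduces to (1.2) by a linear change of variables. Every non-magnetic crystal with a center of symmetry satisfies (1.2).

**Theorem 1.1** (Rough version of Theorems 4.1 and 4.3). *In a biaxial crystal with a cubic nonlinearity, small data give global solutions, which decay like $t^{-1/2}$ and scatter. In a non-magnetic biaxial crystal, this stability holds if and only if the quadratic susceptibility vanishes.*

#### 1.1.2 Anisotropic waves: the existing small data theory

For isotropic waves in three dimensions, cubic nonlinearities are covered by the vector field method of Klainerman [7]. Anisotropic problems have mostly been studied through systems of wave equations with different ellipsoidal light cones.

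- Anderson [1] proved global stability for cubic quasilinear systems in two dimensions whose cones cross transversally.
- Wang [16] studied three dimensional quadratic models related to uniaxial crystals.
- Klainerman and Wang [9] treated cubic semilinear systems in three dimensions using the scaling vector field. They point to biaxial refraction as the harder case still to be understood.

For the biaxial equations themselves, the closest work is that of Liess [10, 11]. He proved the $L^1$–$L^\infty$ decay rate $t^{-1/2}$, and deduced global existence for nonlinearities vanishing to higher order. Mandel and Schippa [13] proved resolvent estimates from a detailed study of the Fresnel surface. To our knowledge, the cubic problem has remained open.

#### 1.1.3 Overview of the problem: why the existing theory does not apply

The rate $t^{-1/2}$ cannot be improved (Remark 7.2), and this creates two difficulties.

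First, the argument of Klainerman and Ponce [8] interpolates the decay estimate with conservation of energy. This gives the rate $t^{-1/4}$ from $L^{4/3}$ to $L^4$. A cubic term then decays like $t^{-3/4}$ in $L^{4/3}$, which is not integrable. With this input one needs a nonlinearity of order at least four.

Second, the equations are quasilinear, and the energy estimate involves $\int\|u\|_{W^{1,\infty}}^2dt$. This integral diverges logarithmically even at the optimal rate. We must therefore recover $t^{-1/2}$ for the nonlinear solution with no loss.

#### 1.1.4 A class of large data

The proof also locates the slow decay, and this allows us to superpose many waves.

**Theorem 1.2** (Rough version of Theorem 4.2). *Data supported in $n$ unit balls, and small in each ball independently of $n$, give a global solution if the balls are far enough apart. In particular, there are global solutions of arbitrarily large energy.*

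### 1.2 Structure of the paper

Section 2 explains the main ideas, Section 3 fixes notation, and Section 4 states the theorems. Section 5 contains the geometry of the wave fronts, and Section 6 the linear estimates. The three theorems are proved in Sections 7, 8 and 9.

## 2. Motivation of the proof and overview of the main ideas

### 2.1 The set of slow decay is small

Anderson and Pasqualotto [2] studied nonlinear waves emitted by distant sources. In their problem, the null condition gives no gain where two fronts cross. Their key observation is that the crossing set is small, so that Hölder's inequality with one factor in $L^\infty$ wastes a power of the large parameter. They measure this set by a change of coordinates adapted to the two fronts.

A similar picture holds for the two fronts emitted by a single source in a crystal. At time $t$, these fronts meet at four points $tv$, where $v$ ranges over a fixed set $\mathcal V$. A whole cone of frequencies has group velocity $v$; this is Hamilton's external conical refraction. In coordinates adapted to that cone (Lemma 5.3), we prove two facts about the slowly decaying part of the wave:

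- at distance $r\ge1$ from $tv$, its amplitude is at most $C(tr)^{-1/2}$;
- its energy within distance $r$ of $tv$ is at most $Cr/t$.

Thus the worst amplitude is essentially confined to a set of bounded volume. It follows that the wave is $O(t^{-1/2})$ in $L^s$ for every $s>4$, and not only in $L^\infty$. This is almost the $L^4$ decay rate of an isotropic wave.

### 2.2 Closing the argument

The gain gives $L^p$–$L^q$ estimates off the line of duality, of the kind known for the wave equation since Strichartz [15]. They show that a cubic term is integrable in time with values in $L^p$, for suitable $p<4/3$. By duality, the same $L^s$ bound turns this into the exact rate $t^{-1/2}$ in $L^\infty$. The highest energy then grows at most like a small power of $t$, which we absorb by interpolation.

### 2.3 Distant sources

For Theorem 1.2 we follow [2] and subtract the solutions emitted by the individual sources. If the sources are at distance $R$, they begin to interact at a time comparable to $R$. Moreover, points of slow decay with the same velocity stay at distance $R$ forever. At most four of them can therefore be close to a given point, however many sources there are.

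## 3. Setup

### 3.1 The equations and the local theory

We write $\langle t\rangle=(1+t^2)^{1/2}$. Implicit constants may depend on $\mathcal W$ and on fixed exponents. Set

$$J(\partial)(E,H)=(\operatorname{curl}H,-\operatorname{curl}E)=\sum_jJ_j\partial_j(E,H).$$

The matrices $J_j$ are symmetric. Let $Q(u)=\nabla^2\mathcal W(u)$ and $Q_0=Q(0)$. The evolution equations in (1.1) read

$$\partial_tu=J(\partial)Q_0u+F(u),\qquad F(u)=J(\partial)\big(\nabla\mathcal W(u)-Q_0u\big). \tag{3.1}$$

We denote the linear flow by $S(t)$, and call $u$ *divergence free* if both $D$ and $B$ are. The term $F(u)$ is always divergence free.

Fix $r_0\in(0,1]$ such that $Q(u)$ is uniformly positive for $|u|\le2r_0$. There the system is symmetric hyperbolic, with symmetrizer $Q(u)$. We use the following standard facts [6, 12].

- Data in $H^N$, $N\ge3$, with $\|u_0\|_\infty\le r_0$ give a unique local solution in $C_tH^N$. It can be continued as long as $\|u(t)\|_{W^{1,\infty}}\le r_0$.
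- The divergence constraints are preserved, and supports propagate with speed at most a constant $c_1$.

### 3.2 Plane waves and the Fresnel surface

A linear plane wave with phase $x\cdot\xi-\omega t$ satisfies

$$\omega D=-\xi\times H,\qquad \omega B=\xi\times E,\qquad E=AD,\qquad H=B. \tag{3.2}$$

Hence, if $\omega\neq0$, then $\omega^2/|\xi|^2$ is an eigenvalue of the quadratic form $A$ restricted to $\xi^\perp$.

Let $\alpha_1<\alpha<\alpha_3$ be the eigenvalues of $A$. The form $A-\alpha I$ has one positive, one zero and one negative eigenvalue. So we can write

$$A=\alpha I+\tfrac\gamma2(a\otimes b+b\otimes a),\qquad |a|=|b|=1,\qquad a\cdot b=\cos\vartheta,$$

with $\gamma>0$ and $0<\vartheta<\pi$. Then $2\alpha_1=2\alpha+\gamma(\cos\vartheta-1)$ and $2\alpha_3=2\alpha+\gamma(\cos\vartheta+1)$. Diagonalizing on $\xi^\perp$ gives Fresnel's formula for the two positive frequencies:

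$$\omega_\pm(\xi)^2=\alpha|\xi|^2+\tfrac\gamma2\Big((a\times\xi)\cdot(b\times\xi)\pm|a\times\xi|\,|b\times\xi|\Big). \tag{3.3}$$

The lines spanned by $a$ and $b$ are the *optic axes*. A frequency $\xi$ is *regular* if it lies on neither axis. At regular frequencies, $\omega_\pm$ are smooth and distinct.

The *Fresnel surface* is $\mathcal S=\{\omega_+=1\}\cup\{\omega_-=1\}$. Its singular points are $\pm a/\sqrt\alpha$ and $\pm b/\sqrt\alpha$.

The *dual medium* is obtained by replacing $A$ with $A^{-1}$. It is also biaxial, and we mark its objects with a star. We define $\mathcal V$ to be the set of the four singular points of $\mathcal S^*$. Note that $\mathcal V=-\mathcal V$.

## 4. Precise statement of the main theorems

### 4.1 Main theorem

**Theorem 4.1** (Global stability in biaxial crystals). *Assume (1.2), and let $1\le p<4/3$. There are an integer $N$ and positive constants $\varepsilon_0,\eta,\kappa,C$ with the following property. Let $u_0$ be divergence free, with*

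$$\varepsilon:=\|u_0\|_{H^N}+\|u_0\|_{W^{5,p}}\le\varepsilon_0.$$

*Then (1.1) has a unique solution $u\in C([0,\infty);H^N)$ with data $u_0$, and*

$$\|u(t)\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-1/2},\qquad \|u(t)\|_{H^N}\le C\varepsilon\langle t\rangle^{C\varepsilon^2}. \tag{4.1}$$

*There is $u_+\in H^3$ with $\|u(t)-S(t)u_+\|_{H^3}\le C\varepsilon^3\langle t\rangle^{-\eta}$. If $u_0$ is supported in the unit ball, then also*

$$|u(t,x)|+|\nabla u(t,x)|\le C\varepsilon\langle t\rangle^{-1/2}\langle\operatorname{dist}(x,t\mathcal V)\rangle^{-\kappa}. \tag{4.2}$$

*For $p\le9/8$, one can take $N=20$.*

### 4.2 A large data global existence result

**Theorem 4.2.** *Assume (1.2). There are positive constants $\varepsilon_1,R_0,M$ with the following property. Let $n\ge1$, and let $x_1,\dots,x_n\in\mathbb R^3$ have pairwise distances at least $R_0n^M$. Let each $u_0^i$ be divergence free and supported in $B(x_i,1)$, with $\|u_0^i\|_{H^{20}}\le\varepsilon_1$. Then the solution with data $\sum_iu_0^i$ is global, and*

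$$\|u(t)\|_{W^{1,\infty}}\lesssim\varepsilon_1\langle t\rangle^{-1/2}$$

*with a constant independent of $n$.*

Taking translates of one nonzero profile makes the energy proportional to $n$.

### 4.3 Quadratic nonlinearities

**Theorem 4.3.** *Suppose that $\mathcal W=W(D)+\frac12|B|^2$, where*

$$W(D)=\tfrac12D\cdot AD+W_3(D)+O(|D|^4)$$

*and $W_3$ is a nonzero cubic form. Let $p>1$ and $N\ge1$. There are divergence free data in $C_c^\infty$, arbitrarily small in $H^N\cap W^{N,p}$, for which (1.1) has no global $C^1$ solution.*

The form $W_3$ vanishes exactly when the quadratic susceptibility does. For $1<p<4/3$, Theorems 4.1 and 4.3 thus decide small data global existence for every non-magnetic biaxial crystal.

**Remark 4.4.** Theorem 4.3 does not cover $p=1$, or data supported in a fixed ball. We do not know whether the exponent $4/3$ in Theorem 4.1 is optimal, or whether the highest energy stays bounded.

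### 4.4 Statement of the auxiliary theorem

Let $\Pi_{\pm}^{\iota}(\xi)$, for $\iota\in\{1,-1\}$, be the spectral projection of the symbol of $J(\partial)Q_0$ for the eigenvalue $-i\iota\omega_\pm(\xi)$. The sum of these four projections is smooth for $\xi\neq0$, and it fixes divergence free fields. For $\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$, let

$$K_t(x)=(2\pi)^{-3}\sum_{\pm,\,\iota}\int e^{i(x\cdot\xi-\iota t\omega_\pm(\xi))}\Pi^\iota_\pm(\xi)\chi(\xi)\,d\xi.$$

Then $S(t)\chi(-i\nabla)f=K_t*f$ for divergence free $f$.

**Theorem 4.5** (Size of the set of slow decay). *Let $4<s\le\infty$, $\nu=\frac12-\frac2s$ and $\Lambda>0$. For $t\ge0$ and $0\le\rho\le\Lambda t$,*

$$\|K_t\|_{L^s(\{\operatorname{dist}(x,t\mathcal V)\ge\rho\})}\lesssim\langle t\rangle^{-1/2}\langle\rho\rangle^{-\nu}. \tag{4.3}$$

The case $s=\infty$, $\rho=0$ is Liess's decay rate at unit frequency.

## 5. Geometry of the wave fronts

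The self-duality of the Fresnel surface and the location of its parabolic points are classical; see [3, 11, 13]. We prove the quantitative statements that we need.

### 5.1 The Fresnel surface near an optic axis

Choose an orthonormal basis $e,e'$ of $a^\perp$ with $b=\cos\vartheta\,a+\sin\vartheta\,e$. Put $\theta=\cos\varphi\,e+\sin\varphi\,e'$ and $\theta^\perp=\partial_\varphi\theta$. For small $\sigma\ne0$, define

$$X(\sigma,\varphi)=\nabla\omega_{\operatorname{sgn}\sigma}(a+\sigma\theta).$$

**Lemma 5.1.** *For small $|\sigma|$, the map $X$ extends across $\sigma=0$ as a smooth immersion. Moreover:*

1. *$X(0,\cdot)$ parametrizes, with constant speed, a circle in the plane $a\cdot X=\sqrt\alpha$.*
2. *$\alpha^{-1/2}a\cdot X=1-\sigma^2k(\sigma,\varphi)$, where $k$ is smooth and positive.*
3. *For small $\zeta\in a^\perp\setminus\{0\}$, the derivatives of order $j\ge1$ of $\zeta\mapsto\omega_\pm(a+\zeta)$ are $O(|\zeta|^{1-j})$. The norm of its Hessian and the absolute value of its Hessian determinant are both comparable to $|\zeta|^{-1}$.*

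*The analogous statements hold near $-a$ and $\pm b$.*

*Proof.* For $\xi=a+\sigma\theta$ we have $|a\times\xi|=|\sigma|$. By (3.3), the function $\Omega(\sigma,\varphi)=\omega_{\operatorname{sgn}\sigma}(\xi)$ is smooth across $\sigma=0$. We compute

$$(a\times\xi)\cdot(b\times\xi)=\sigma^2\cos\vartheta-\sigma\sin\vartheta\cos\varphi,\qquad |b\times\xi|=\sin\vartheta-\sigma\cos\vartheta\cos\varphi+O(\sigma^2).$$

With $m=\frac\gamma2(1-\cos\varphi)\in[0,\gamma]$, this gives

$$\Omega^2=\alpha+\sigma m\sin\vartheta+\sigma^2(\alpha+m\cos\vartheta)+O(\sigma^3).$$

Therefore $\Omega=\sqrt\alpha+\sigma h_0(1-\cos\varphi)+\sigma^2k_0(\varphi)+O(\sigma^3)$, where

$$h_0=\frac{\gamma\sin\vartheta}{4\sqrt\alpha}>0,\qquad 8\alpha^{3/2}k_0=4\alpha(\alpha+m\cos\vartheta)-m^2\sin^2\vartheta.$$

The last expression is concave in $m$. It equals $4\alpha^2$ at $m=0$, and $(2\alpha+\gamma\cos\vartheta)^2-\gamma^2=4\alpha_1\alpha_3$ at $m=\gamma$. Hence $k_0>0$.

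By the chain rule and Euler's identity,

$$X=(\Omega-\sigma\Omega_\sigma)\,a+X',\qquad X'=\Omega_\sigma\theta+\sigma^{-1}\Omega_\varphi\theta^\perp.$$

Both terms are smooth, and $\Omega-\sigma\Omega_\sigma=\sqrt\alpha-\sigma^2k_0+O(\sigma^3)$. This proves (2). At $\sigma=0$ we have

$$X'=h_0(\theta-e),\qquad \partial_\varphi X'=h_0\theta^\perp,\qquad \partial_\sigma X'=2k_0\theta+k_0'\theta^\perp.$$

This proves (1), and shows that $X$ is an immersion.

Finally, $X'$ is the gradient of $\omega_\pm(a+\zeta)$ at $\zeta=\sigma\theta$. The Hessian therefore maps $\theta$ to $\partial_\sigma X'$, and $\theta^\perp$ to $\sigma^{-1}\partial_\varphi X'$. Its norm is comparable to $|\sigma|^{-1}$, and its determinant is $\sigma^{-1}(2h_0k_0+O(\sigma))$. The derivative bounds hold because $\omega_\pm(a+\zeta)$ is a smooth function of $(\zeta,|\zeta|)$. ∎

### 5.2 Duality

A *state* at $\xi\in\mathcal S$ is a real solution of (3.2) with $\omega=1$, normalized by $E\cdot D=1$.

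**Lemma 5.2.** *Let $(E,H)$ be a state at $\xi\in\mathcal S$, and let $v=E\times H$. Then $v\in\mathcal S^*$. The pair $(E^*,H^*)=(D,B)$ is a state of the dual medium at $v$, and $E^*\times H^*=\xi$. If $\xi$ is regular and lies on the sheet $\{\omega=1\}$, then $v=\nabla\omega(\xi)$.*

*Proof.* From (3.2),

$$E\cdot B=D\cdot H=D\cdot\xi=0,\qquad H\cdot B=\xi\cdot(E\times H)=E\cdot D=1.$$

Expanding triple products gives

$$E=-v\times B,\qquad H=v\times D,\qquad D\times B=D\times(\xi\times E)=\xi.$$

The first two identities are (3.2) for the dual medium, with $(D^*,B^*)=(E,H)$.

At a regular point the eigenvalue is simple. Differentiate the first two equations in (3.2) with respect to $\xi$, and pair the result with $(E,H)$. By symmetry, the derivatives of the eigenvector cancel. What remains is $(E\cdot D+H\cdot B)\,d\omega=2(E\times H)\cdot d\xi$. ∎

### 5.3 A change of coordinates near the meeting points

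**Lemma 5.3.** *Let $\xi_0\in\mathcal S$ be a regular point of the sheet $\{\omega=1\}$, and let $v=\nabla\omega(\xi_0)$.*

1. *If $v\notin\mathcal V$, then $\nabla^2\omega(\xi_0)$ has rank two.*
2. *If $v\in\mathcal V$, there are coordinates $\xi=\lambda Y(\sigma,\varphi)$ on a conic neighborhood of $\xi_0=Y(0,\varphi_0)$ in which*

$$\omega(\xi)=\lambda,\qquad \omega(\xi)-v\cdot\xi=\lambda\sigma^2. \tag{5.1}$$

*The vectors $Y$, $\partial_\varphi Y$, $\partial_\varphi^2Y$ are linearly independent at $\sigma=0$.*

*Proof.* Suppose that $v\notin\mathcal V$, and let $\{\omega^*=1\}$ be the sheet of $\mathcal S^*$ through $v$. Lemma 5.2, applied to both media, gives $\nabla\omega^*(\nabla\omega(\xi))=\xi$ for $\xi\in\mathcal S$ near $\xi_0$. Hence $\nabla^2\omega(\xi_0)$ is injective on the tangent plane of $\mathcal S$. It annihilates $\xi_0$ by homogeneity, so its rank is two.

Suppose that $v\in\mathcal V$. Let $X^*$ be the map of Lemma 5.1 for the dual medium at $v$. By Lemma 5.2, each $X^*(\sigma,\varphi)$ with $\sigma\neq0$ equals $E^*\times H^*$ for a dual state at a point near $v$, and it lies in $\mathcal S$.

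The dual states at $v$ form an ellipse in a two dimensional space. Their image $\mathcal C$ under the quadratic map $E^*\times H^*$ is thus a possibly degenerate ellipse. By compactness of the set of states, $\mathcal C$ contains the circle $X^*(0,\cdot)$, so it equals this circle. Lemma 5.2 gives $\xi_0\in\mathcal C$, say $\xi_0=X^*(0,\varphi_0)$.

Near $\xi_0$, the surface $\mathcal S$ is smooth and transversal to rays, and $X^*$ is an immersion into it. So $\xi=\lambda X^*(\sigma,\varphi)$ defines coordinates, and $\omega=\lambda$. By Lemma 5.1(2), $\omega-v\cdot\xi=\lambda\sigma^2k$ with $k>0$. Replacing $\sigma$ by $\sigma\sqrt k$ gives (5.1). The last assertion holds because $Y(0,\cdot)$ is a circle in a plane that misses the origin. ∎

## 6. Estimates for the linear equation

### 6.1 An oscillatory integral

We use stationary phase with parameters and van der Corput's lemma, as in [14, Chapter VIII].

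**Lemma 6.1.** *Let $\Phi$ be real and smooth on $B(0,2)\subset\mathbb R^2$, and let $\psi\in C_c^\infty(B(0,1))$. Assume fixed bounds on all derivatives of $\psi$, and on the derivatives of $\Phi$ of order at least two. Suppose that $|\nabla^2\Phi|\gtrsim1$ and $|\det\nabla^2\Phi|\ge\delta$, where $0<\delta\le1$. Then, for $\tau>0$,*

$$\Big|\int e^{i\tau\Phi}\psi\,dz\Big|\lesssim\tau^{-1}\delta^{-1/2}.$$

*Proof.* We may assume that $\tau\ge1$. Use a partition of unity, a translation and a rotation. Then $\psi$ is supported in $B(0,\ell)$, and $|\partial_1^2\Phi|\gtrsim1$ on $B(0,\sqrt\ell)$, where $\ell$ is a small fixed constant.

If $|\partial_1\Phi(0)|\ge C\ell$ with $C$ large, one integration by parts gives $O(\tau^{-1})$.

Otherwise, for each $|z_2|\le\ell$, the equation $\partial_1\Phi=0$ has a unique root $z_1=O(\ell)$ in the larger disc. Let $\phi(z_2)$ be the critical value. By stationary phase, the $z_1$ integral equals $\tau^{-1/2}e^{i\tau\phi(z_2)}\psi_\tau(z_2)$, with $\psi_\tau$ bounded in $C^1$. Since $\phi''=\det\nabla^2\Phi/\partial_1^2\Phi$, van der Corput's lemma gives a further factor $(\tau\delta)^{-1/2}$. ∎

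### 6.2 Proof of Theorem 4.5

For $t\le1$, the kernels $K_t$ are uniformly Schwartz. So let $t\ge1$. Complex conjugation and the symmetry $\mathcal V=-\mathcal V$ reduce us to the terms with $\iota=1$. Fix one sheet $\omega=\omega_\pm$.

By a finite partition of unity, it suffices to treat an amplitude supported in a small conic neighborhood of one direction. We call the resulting integral $K$. Plancherel's theorem gives $\|K\|_2\lesssim1$.

**Step 1: regular directions with $\nabla\omega\notin\mathcal V$.** Write $\xi=\lambda(\xi_0+\zeta)$ with $\zeta\perp\xi_0$, and fix $\lambda$. By Lemma 5.3(1), the Hessian of the phase in $\zeta$ is nondegenerate. Lemma 6.1 gives $\|K\|_\infty\lesssim t^{-1}$.

**Step 2: the optic axes.** Write $\xi=\lambda(a+\zeta)$, and decompose smoothly into pieces on which $|\zeta|\sim\delta$, with $\delta$ dyadic. On such a piece the eigenvalues are separated by $c\delta$. The contour integral formula for the spectral projections then bounds their derivatives of order $j$ by $C\delta^{-j}$.

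Put $\zeta=\delta z$, and apply Lemma 6.1 on finitely many discs, with

$$\tau=\lambda t\delta,\qquad \Phi(z)=\delta^{-1}\big(t^{-1}x\cdot(a+\delta z)-\omega(a+\delta z)\big).$$

By Lemma 5.1(3), its hypotheses hold with determinant comparable to $\delta$. The piece is bounded by

$$C\delta^2(t\delta)^{-1}\delta^{-1/2}=C\delta^{1/2}t^{-1}.$$

Summing over $\delta$ gives $\|K\|_\infty\lesssim t^{-1}$.

In Steps 1 and 2, interpolation with $L^2$ gives $\|K\|_s\lesssim t^{-1+2/s}=t^{-1/2-\nu}$. This implies (4.3), since $\rho\le\Lambda t$.

**Step 3: amplitude near a meeting point.** In the remaining case we use the coordinates (5.1). With $y=x-tv$,

$$K=\iiint e^{i\lambda(y\cdot Y(\sigma,\varphi)-t\sigma^2)}\psi(\lambda,\sigma,\varphi)\,d\lambda\,d\sigma\,d\varphi,$$

where $\psi$ is smooth and $\lambda\sim1$ on its support. We claim that

$$|K|\lesssim t^{-1/2}\langle y\rangle^{-1/2}. \tag{6.1}$$

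Fix a small $c>0$, depending only on the chart $Y$. Choose the conic neighborhood so small that $|\nabla\omega-v|\le c/2$ on it. If $|y|\ge ct$, the gradient in $\xi$ of the phase has size at least $|y|/2$. Integration by parts then proves (6.1).

Let $|y|\le ct$, and put $w=y/t$. The function $\sigma\mapsto w\cdot Y-\sigma^2$ has a unique critical point, which is nondegenerate and of size $O(|w|)$. Its critical value is $w\cdot Y(0,\varphi)+O(|w|^2)$, and this expansion may be differentiated in $\varphi$. Stationary phase in $\sigma$ gives

$$K=t^{-1/2}\iint e^{i\lambda g(\varphi)}\widetilde\psi(\lambda,\varphi)\,d\lambda\,d\varphi,\qquad \|g-y\cdot Y(0,\cdot)\|_{C^3}\lesssim c|y|.$$

Here $\widetilde\psi$ is compactly supported and bounded in $C^1$, uniformly in $w$ and $t$.

By the linear independence in Lemma 5.3, $|g|+|g'|+|g''|\gtrsim|y|$ at $\varphi_0$. Since $\|g\|_{C^3}\lesssim|y|$ and the support in $\varphi$ is small, one of $|g|$, $|g'|$, $|g''|$ is $\gtrsim|y|$ on the whole support. In the first case we integrate by parts in $\lambda$, and in the second in $\varphi$. In the third we use van der Corput's lemma. This proves (6.1).

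**Step 4: energy near a meeting point.** We claim that, for $r\ge1$,

$$\|K\|_{L^2(|y|\le r)}\lesssim(r/t)^{1/2}. \tag{6.2}$$

Let $f$ be supported in $\{|y|\le r\}$, with $\|f\|_2=1$. Put

$$G(\lambda,\sigma,\varphi)=\psi\int e^{i\lambda y\cdot Y}f(y)\,dy.$$

Plancherel's theorem and the change of coordinates give $\|G\|_2\lesssim1$ and $\|\partial_\sigma G\|_2\lesssim r$.

Fix $\lambda$ and $\varphi$. The Fourier transform of $e^{-it\lambda\sigma^2}$ in $\sigma$ has size $Ct^{-1/2}$, so

$$\Big|\int e^{-it\lambda\sigma^2}G\,d\sigma\Big|\lesssim t^{-1/2}\|\mathcal F_\sigma G\|_{L^1}\lesssim t^{-1/2}\|G\|_{L^2_\sigma}^{1/2}\|\partial_\sigma G\|_{L^2_\sigma}^{1/2}.$$

Now integrate in $(\lambda,\varphi)$ over a bounded set and use Hölder's inequality. We obtain $|\int Kf\,dy|\lesssim t^{-1/2}r^{1/2}$, which is (6.2).

**Step 5: conclusion.** By (6.1) and (6.2),

$$\|K\|_{L^s(\langle y\rangle\sim r)}\lesssim(tr)^{-\frac12(1-\frac2s)}(r/t)^{\frac1s}=t^{-1/2}r^{-\nu}.$$

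Since $\nu>0$, we can sum over dyadic $r\gtrsim\langle\rho\rangle$. ∎

### 6.3 Decay estimates

For $9/8\le p<4/3$, put $q=3p$, and choose $\beta$ such that

$$\max\Big\{\frac2p-1,\ \frac23\Big\}<2\beta<\frac8{9p}. \tag{6.3}$$

This interval is nonempty. For $p=9/8$ we take $\beta=0.39$.

**Proposition 6.2.** *For divergence free $f\in W^{4,p}$,*

$$\|S(t)f\|_q\lesssim\langle t\rangle^{-\beta}\|f\|_{W^{4,p}},\qquad \|S(t)f\|_\infty\lesssim\langle t\rangle^{-1/2}\|f\|_{W^{4,p}}. \tag{6.4}$$

*Let $\nu=\frac12-\frac2{p'}>0$ and $\rho\le\Lambda t$. If $\operatorname{dist}(x-y,t\mathcal V)\ge\rho$ for every $y\in\operatorname{supp}f$, then*

$$|S(t)f(x)|\lesssim\langle t\rangle^{-1/2}\langle\rho\rangle^{-\nu}\|f\|_{W^{4,p}}. \tag{6.5}$$

*Proof.* Choose $\chi$ with $\sum_{j\in\mathbb Z}\chi(2^{-j}\xi)=1$ for $\xi\neq0$. Let $\widetilde K_t$ be the kernel associated with $|\xi|^{-4}\chi$. By scaling,

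$$S(t)f=G_t^0*f+G_t^1*\Delta^2f,$$

where

$$G_t^0=\sum_{j<0}2^{3j}K_{2^jt}(2^j\,\cdot),\qquad G_t^1=\sum_{j\ge0}2^{-j}\widetilde K_{2^jt}(2^j\,\cdot).$$

Let $s>4$. We apply (4.3) to each term, using $\langle2^jt\rangle\ge\min(1,2^j)\langle t\rangle$ and the same inequality for $\rho$. The terms with $j<0$ carry the factor $2^{j(3/s'-1/2-\nu)}\le2^j$. The terms with $j\ge0$ carry a factor at most $2^{-j}$. Hence $G_t^0$ and $G_t^1$ both satisfy (4.3).

Since $p'>4$, Hölder's inequality now gives (6.5) and the second estimate in (6.4).

For the first estimate, define

$$\frac1{p_1}=\frac12+\frac1{2\beta}\Big(\frac1p-\frac12\Big),\qquad \frac1{q_1}=\frac12-\frac1{2\beta}\Big(\frac12-\frac1q\Big).$$

By (6.3), we have $1/p_1\le1$, $1/q_1\ge0$ and

$$\frac1{p_1}-\frac1{q_1}=\frac1{3p\beta}>\frac34.$$

So Young's inequality applies with a kernel in some $L^s$, $s>4$. It shows that convolution with $G_t^0$ or $G_t^1$ maps $L^{p_1}$ to $L^{q_1}$ with norm $O(\langle t\rangle^{-1/2})$. These convolutions are also uniformly bounded on $L^2$. The Riesz–Thorin theorem, with parameter $2\beta$, finishes the proof. ∎

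## 7. Proof of Theorem 4.1

If $p<9/8$, Hölder's inequality gives $\|u_0\|_{W^{5,9/8}}\lesssim\varepsilon$. So we may assume that $9/8\le p<4/3$, and take $q$ and $\beta$ as in Section 6.3. Since $3\beta>1$, we can choose $N\ge8$ and $\eta>0$ such that

$$\beta(3-\mu)\ge1+2\eta,\qquad \mu:=\frac6{N-2}. \tag{7.1}$$

For $p=9/8$, the values $N=20$ and $\eta=0.02$ work.

Define

$$\|w\|_{Z_T}=\sup_{0\le t\le T}\Big(\langle t\rangle^\beta\|w(t)\|_q+\langle t\rangle^{1/2}\|w(t)\|_{W^{1,\infty}}\Big).$$

For $0<c\le1/2$ and $0\le T_0\le t$, splitting the integral at $t/2$ gives

$$\int_{T_0}^t\langle t-s\rangle^{-c}\langle s\rangle^{-1-\eta}ds\lesssim\langle t\rangle^{-c}\langle T_0\rangle^{-\eta}. \tag{7.2}$$

Let $f(s)$ be divergence free, and suppose that it vanishes for $s<T_0$. By (6.4) and (7.2),

$$\Big\|\int_0^tS(t-s)f(s)\,ds\Big\|_{Z_T}\lesssim\langle T_0\rangle^{-\eta}\sup_{s\le T}\langle s\rangle^{1+\eta}\|f(s)\|_{W^{5,p}}. \tag{7.3}$$

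The next lemma requires smallness only in $W^{1,\infty}$. This will matter in Section 8.

**Lemma 7.1.** *There is $\delta_0\in(0,r_0]$ with the following property. Let $\delta\le\delta_0$ and $L>0$. Suppose that a solution $u\in C([0,T];H^N)$ satisfies*

$$\|u(t)\|_{W^{1,\infty}}\le\delta\langle t\rangle^{-1/2},\qquad \|u(t)\|_q\le L\langle t\rangle^{-\beta},\qquad \|u(0)\|_{H^N}\le L.$$

*Then, with constants independent of $L$ and $T$,*

$$\|u(t)\|_{H^N}\lesssim L\langle t\rangle^{C\delta^2},\qquad \|F(u(t))\|_{W^{5,p}}\lesssim L^3\langle t\rangle^{-1-\eta}. \tag{7.4}$$

*Proof.* For a multi-index $I$ with $|I|\le N$, put $u_I=\partial^Iu$ and $Q=Q(u)$. Then

$$\partial_tu_I=J(\partial)(Qu_I)+R_I,\qquad R_I=\sum_jJ_j\big([\partial^I,Q]\partial_ju-(\partial_jQ)u_I\big).$$

By (1.2), $Q-Q_0$ vanishes to second order at $u=0$. The Moser inequalities [12, Chapter 2] give

$$\|R_I\|_2\lesssim\|\nabla Q\|_\infty\|u\|_{H^N}+\|Q-Q_0\|_{H^N}\|\nabla u\|_\infty\lesssim\|u\|_{W^{1,\infty}}^2\|u\|_{H^N}.$$

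The equation also gives $\|\partial_tQ\|_\infty\lesssim\|u\|_{W^{1,\infty}}^2$. The operator $J(\partial)$ is skew-adjoint. After the usual regularization, we therefore obtain

$$\frac d{dt}\sum_{|I|\le N}\int u_I\cdot Qu_I\,dx\lesssim\delta^2\langle t\rangle^{-1}\|u\|_{H^N}^2.$$

Grönwall's inequality proves the first estimate in (7.4). We choose $\delta_0$ so that $C\delta_0^2\le\eta$.

For the second estimate, note that $\nabla\mathcal W(u)-Q_0u$ vanishes to third order. Each of its derivatives of order at most six is bounded by a sum of terms

$$C|\nabla^{j_1}u|\,|\nabla^{j_2}u|\,|\nabla^{j_3}u|,\qquad j_1+j_2+j_3\le6.$$

Indeed, after the three factors of highest order are selected, any other factor carries at most one derivative, and is bounded.

We use Hölder's inequality with $q=3p$, interpolation of derivatives in $L^q$, and the embedding $H^N\subset W^{N-2,q}$. They give

$$\|F(u)\|_{W^{5,p}}\lesssim\|u\|_q^2\|u\|_{W^{6,q}}\lesssim\|u\|_q^{3-\mu}\|u\|_{H^N}^{\mu}\lesssim L^3\langle t\rangle^{-\beta(3-\mu)+\eta}.$$

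The claim follows from (7.1). ∎

We now prove the theorem.

**Step 1: global existence.** By (6.4), there is $C_0\ge1$ such that $\|S(t)u_0\|_{Z_T}\le C_0\varepsilon$ for all $T$. Suppose that the solution exists on $[0,T]$, and that $\|u\|_{Z_T}\le3C_0\varepsilon$. For small $\varepsilon_0$, Lemma 7.1 applies with $\delta=L=3C_0\varepsilon$. Duhamel's formula and (7.3) give

$$\|u\|_{Z_T}\le C_0\varepsilon+C\varepsilon^3\le2C_0\varepsilon.$$

The quantity $\|u\|_{Z_T}$ is continuous in $T$, because $u\in C_tH^N$. So the improved bound holds on the whole interval of existence. By the continuation criterion, the solution is global. This proves (4.1), together with

$$\|F(u(t))\|_{W^{5,p}}\lesssim\varepsilon^3\langle t\rangle^{-1-\eta}. \tag{7.5}$$

**Step 2: scattering.** We have $W^{5,p}\subset H^3$, and $S(t)$ is uniformly bounded on $H^3$. By (7.5), the field

$$u_+=u_0+\int_0^\infty S(-s)F(u(s))\,ds$$

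has the stated property.

**Step 3: location of the slow decay.** Suppose that $u_0$ is supported in the unit ball. Then $u(s)$ and $F(u(s))$ are supported in $\{|y|\le1+c_1s\}$. Fix $(t,x)$ with $|x|\le1+c_1t$, and let $\rho=\operatorname{dist}(x,t\mathcal V)$. By (4.1), we may assume that $\rho$ is large. Then $\rho\lesssim t$.

Choose a small constant $c>0$. For $s\le c\rho$ and $|y|\le1+c_1s$, we have

$$t-s\ge t/2,\qquad \operatorname{dist}(x-y,(t-s)\mathcal V)\ge\rho/2.$$

We apply (6.5) to the data and to the part $s\le c\rho$ of the Duhamel integral. By (7.5), these contribute $O(\varepsilon t^{-1/2}\rho^{-\nu})$ to $|u|+|\nabla u|$. By (6.4) and (7.2), the part $s\ge c\rho$ contributes $O(\varepsilon^3t^{-1/2}\rho^{-\eta})$. This proves (4.2) with $\kappa=\min(\nu,\eta)$. ∎

**Remark 7.2.** The rate in (4.1) is attained. Take a regular point on one of the circles $\mathcal C$ from the proof of Lemma 5.3. There $\nabla\omega=v\in\mathcal V$, by Lemma 5.2.

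Let $\widehat f$ be a nonnegative bump near this point, multiplied by a smooth real eigenvector of the corresponding mode, and let $u_0=\varepsilon\operatorname{Re}f$. Stationary phase in (5.1) gives

$$(S(t)u_0)(tv)=\varepsilon t^{-1/2}(z+o(1)),\qquad z\neq0.$$

The Duhamel term is $O(\varepsilon^3t^{-1/2})$, so it cannot cancel this when $\varepsilon$ is small.

## 8. Proof of Theorem 4.2

Take $p=9/8$ and $N=20$, and put $R=R_0n^M$. Since $u_0^i$ is supported in a unit ball, $\|u_0^i\|_{W^{5,p}}\lesssim\varepsilon_1$. Let $u^i$ be the global solution with data $u_0^i$, given by Theorem 4.1. All implicit constants below are independent of $n$ and $R$.

**Step 1: the superposition.** Fix $(t,x)$. For each $v\in\mathcal V$, at most one index $i$ satisfies $|x-x_i-tv|<R/2$. Hence (4.2), translated to each source, gives

$$\sum_i\big(|u^i|+|\nabla u^i|\big)(t,x)\lesssim\varepsilon_1\langle t\rangle^{-1/2}(4+nR^{-\kappa})\lesssim\varepsilon_1\langle t\rangle^{-1/2}, \tag{8.1}$$

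provided that $M\ge1/\kappa$ and $R_0\ge1$. We also have $\|\sum_iu^i(t)\|_q\lesssim n\varepsilon_1\langle t\rangle^{-\beta}$.

**Step 2: the interaction.** Let $u$ be the local solution with data $\sum_iu_0^i$, and let $\Psi=u-\sum_iu^i$. The supports of the $u^i$ are disjoint until the time $T_0=(R-2)/(2c_1)$. By uniqueness, $\Psi=0$ until then. For $t\ge T_0$,

$$\Psi(t)=\int_{T_0}^tS(t-s)\Big(F(u)-\sum_iF(u^i)\Big)(s)\,ds.$$

Assume that $\|\Psi\|_{Z_T}\le\varepsilon_1$. By Step 1, the solution $u$ satisfies the hypotheses of Lemma 7.1 with $\delta=C\varepsilon_1$ and $L=Cn\varepsilon_1$. The condition $\delta\le\delta_0$ holds for a choice of $\varepsilon_1$ independent of $n$. Now (7.3), (7.4) and (7.5) give

$$\|\Psi\|_{Z_T}\lesssim n^3\varepsilon_1^3R^{-\eta}.$$

If $M\ge3/\eta$ and $R_0$ is large, then $\|\Psi\|_{Z_T}\le\varepsilon_1/2$. The continuity argument closes, and $u$ is global. The decay estimate follows from (8.1). ∎

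## 9. Proof of Theorem 4.3

We cut off a plane wave that forms a shock, as in the one dimensional theory of John [5]. Localizing a one dimensional singularity to a thin cap by finite speed of propagation is a familiar device; compare Lindblad's counterexamples [4].

**Step 1: a genuinely nonlinear direction.** The unit vectors $d$ with $d\cdot Ad>\alpha$ that are not eigenvectors of $A$ form a nonempty open subset of the sphere. So we can choose one with $W_3(d)\ne0$.

Let $\xi_0$ be a unit vector in $\operatorname{span}(d,Ad)$ orthogonal to $d$. Then $d$ is an eigenvector of $A$ restricted to $\xi_0^\perp$, with eigenvalue $d\cdot Ad>\alpha$. By the min-max principle, the other eigenvalue is at most $\alpha$. Thus $\xi_0$ is regular, and $d$ belongs to the larger speed $c_0=\omega_+(\xi_0)$.

Consider solutions that depend only on $t$ and $s=\xi_0\cdot x$, with $D,B\perp\xi_0$. They solve a $4\times4$ hyperbolic system. Its squared speeds are the eigenvalues of $\nabla^2W(D)$ restricted to $\xi_0^\perp$. The largest of these is simple near $D=0$, and its derivative there in the direction $d$ is $6W_3(d)\ne0$.

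Let $\Gamma(r)$ be the integral curve through $0$ of the eigenvector for the largest speed, and let $c(r)$ be the speed along it. Then $c(0)=c_0$ and $c'(0)\ne0$. We obtain solutions $U=\Gamma(r(t,s))$ from

$$\partial_tr+c(r)\partial_sr=0.$$

Take $r(0,s)=\delta f(s)$, where $f\in C_c^\infty(-1,0)$ is fixed and nonzero, and $\delta$ is small. By the method of characteristics, $|U|\lesssim\delta$, and $U$ is smooth until a time $T\sim\delta^{-1}$. Its gradient is unbounded near a point $(T,s_*)$ with $s_*=c_0T+O(1)$.

**Step 2: the domain of dependence.** The function $\omega_+(\xi)$ is the norm of a symmetric matrix that is linear in $\xi$. So it is the support function of a symmetric convex body $\mathcal K$. Along $U$, the characteristic speeds in a unit direction $\xi$ are at most $(1+C\delta)\omega_+(\xi)$.

Put $v_0=\nabla\omega_+(\xi_0)$ and $x_*=Tv_0+(s_*-c_0T)\xi_0$, so that $\xi_0\cdot x_*=s_*$. Define

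$$\mathcal D_t=x_*-(1+C\delta)(T+1-t)\mathcal K.$$

Let $u$ be a $C^1$ solution on $[0,T]\times\mathbb R^3$ that agrees with $U$ on $\mathcal D_0$ at time zero. The difference $w=u-U$ satisfies

$$\partial_tw=\sum_jJ_jQ(U)\partial_jw+O(|w|)$$

on compact subsets of $\{t<T\}$. The boundary of $\mathcal D_t$ moves inward at least as fast as every characteristic speed. The energy estimate for $\int_{\mathcal D_t}w\cdot Q(U)w\,dx$ therefore gives $u=U$ on $\mathcal D_t$ for $t<T$.

These sets contain a fixed neighborhood of $x_*$, so $\nabla u$ is unbounded near $(T,x_*)$. This is a contradiction, and no such $u$ exists.

**Step 3: small data with the same values on $\mathcal D_0$.** A point of $\mathcal D_0$ has the form $x=x_*-T'k$, with $k\in\mathcal K$ and $T'=T+O(1)$. Since $k\cdot\xi_0\le c_0$, we have $\xi_0\cdot x\ge-C_1$ for a constant $C_1$.

Suppose also that $\xi_0\cdot x\le0$. Then $k\cdot\xi_0\ge c_0-C/T$. For a unit vector $e\perp\xi_0$ and small $\tau>0$, the smoothness of $\omega_+$ near $\xi_0$ gives

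$$k\cdot(\xi_0+\tau e)\le\omega_+(\xi_0+\tau e)\le c_0+\tau v_0\cdot e+C\tau^2.$$

Taking $\tau=T^{-1/2}$, we find that $(k-v_0)\cdot e\lesssim T^{-1/2}$. Hence the component $x^\perp$ of $x$ orthogonal to $\xi_0$ satisfies $|x^\perp|\le C_2\sqrt T$.

Let $P(s)$ be the pair of vector potentials orthogonal to $\xi_0$ that satisfies $\xi_0\times P'(s)=U(0,s)$ and vanishes for $s\ge0$. All derivatives of $P$ are $O(\delta)$. Choose a cutoff $\chi$ equal to $1$ near

$$\{-C_1\le\xi_0\cdot x\le0,\ |x^\perp|\le C_2\sqrt T\},$$

with uniformly bounded derivatives and with support of measure $O(T)$. Set

$$u_0=\operatorname{curl}\big(\chi(x)P(\xi_0\cdot x)\big),$$

where the curl acts on each of the two potentials.

These data are smooth, compactly supported and divergence free. They agree with $U(0)$ on $\mathcal D_0$, so Step 2 rules out a global $C^1$ solution. Finally,

$$\|u_0\|_{H^N}+\|u_0\|_{W^{N,p}}\lesssim\delta\,(T^{1/2}+T^{1/p})\lesssim\delta^{1/2}+\delta^{1-1/p},$$

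which tends to zero with $\delta$. ∎
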